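\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}{Conjecture}[section]
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\av}{av}
\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\ii}{\sqrt{-1}}

\title[Growth of discs and the canonical bundle]{Polynomial Growth of Holomorphic Discs and Positivity of the Canonical Bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $M$ be a compact K\"ahler manifold whose canonical bundle is nef but not big. We prove that almost every point of $M$ is the center of holomorphic discs with arbitrarily large derivative and with characteristic bounded by a power of that derivative. It follows that a compact K\"ahler manifold with a nonpositively curved Finsler or jet metric either has ample canonical bundle or is covered by entire curves of polynomial growth. We also obtain a criterion for ampleness, with a sharp growth condition, in terms of plurisubharmonic functions on a covering.
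\end{abstract}
\maketitle

\section{Introduction}\label{sec:introduction}

Negative curvature restricts the holomorphic curves in a complex manifold, and such restrictions are expected to make the canonical bundle positive. For a K\"ahler metric with negative holomorphic sectional curvature, the canonical bundle is ample by the work of Wu--Yau \cite{WY16} and Tosatti--Yang \cite{TY17}. Quasi-negative curvature is enough, by Diverio--Trapani \cite{DT19} and Wu--Yau \cite{WY16b}. Wan \cite{Wan26} extended this to Hermitian metrics on compact K\"ahler manifolds, which is the K\"ahler case of a conjecture of Yang and Zheng \cite[Conjecture~1.1(b)]{YZ19}.

These proofs use the Chern--Lu formula, and hence the fact that the metric is a quadratic form. The metrics that arise in hyperbolicity problems are often Finsler metrics, or depend on higher derivatives of a curve \cite{GG80,Dem97}. In that setting the guiding statement is one direction of a conjecture of Lang.

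\begin{conjecture}[\cite{Lang86}]\label{conj:Lang}
If a projective manifold is not of general type, then the union of its nonconstant entire curves is Zariski dense.
\end{conjecture}

There has been much recent progress. A preprint of OpenAI \cite{OAI26} proves, by a variational argument on discs, that a compact hyperbolic K\"ahler manifold has ample canonical bundle; see also Li--Sun--Wang--Zhou \cite{LSWZ26}. Qin and Tian \cite{QT26} removed the K\"ahler assumption. This covers strictly negative Finsler and jet curvature, and extends earlier work of Golota \cite{Gol17}. Zhang \cite{Zh26} proved that a nef canonical bundle on a compact K\"ahler manifold is big once the derivatives of the discs centered at one point are bounded.

Thus a nef canonical bundle that is not big produces discs with large derivative. These results give no bound on the area of the discs, and so they produce no entire curve through a given point. Nor do they apply to nonpositive curvature, which does not bound derivatives. Our main result supplies an area bound.

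For a holomorphic map $f$ defined near the closed unit disc $\overline\DD$, put
\[
 T(f,\omega)=\frac1{2\pi}\int_\DD\log\frac1{|z|^2}\,f^*\omega .
\]
We call $f$ a \emph{closed disc} with center $f(0)$. When $K_M$ is nef, we write $\nu$ for its numerical dimension.

\begin{theorem}\label{thm:main}
Let $(M,\omega)$ be a compact K\"ahler manifold of dimension $n$. Suppose that $K_M$ is nef and $\nu<n$. For almost every $x\in M$ there are a constant $C$ and closed discs $f_j$ centered at $x$ such that
\[
 R_j:=|f_j'(0)|_\omega\longrightarrow\infty,
 \qquad
 T(f_j,\omega)\leq C\,R_j^{\,2n/(n-\nu)} .
\]
\end{theorem}

For $\nu=0$ the exponent is $2$, and complex tori show that it cannot be lowered.

The first application is to nonpositive curvature. Jet metrics are defined in Section~\ref{sec:conventions}; they include all Hermitian and Finsler metrics. The number $\gamma(\alpha,x)$, also defined there, is a Seshadri constant of a semipositive $(1,1)$-form $\alpha$. It is positive wherever $\alpha$ is positive definite.

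\begin{theorem}\label{thm:jet}
Let $M$ be a compact K\"ahler manifold with a jet metric of nonpositive curvature, of any order. Then $K_M$ is nef. If $K_M$ is not ample, then $\nu<n$ and the following hold.
\begin{enumerate}
\item Every point of $M$ lies on a nonconstant entire curve $g$ with
\[
 |g'(z)|_\omega\leq C(1+|z|)^{\nu/(n-\nu)} .
\]
\item If the curvature is at most $-\alpha$, then $\gamma(\alpha,x)\leq\nu/(n-\nu)$ for almost every $x$.
\end{enumerate}
\end{theorem}

Part (1) proves Conjecture~\ref{conj:Lang} for these manifolds, in the stronger form that entire curves of finite order cover $M$. It uses no case of the abundance conjecture. Part (2) gives the following.

\begin{corollary}\label{cor:quasi}
Let $M$ be a compact K\"ahler manifold with a jet metric of curvature at most $-\alpha$, where $\alpha\geq0$ is positive definite at some point. Then $K_M$ is ample in each of the following cases:
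\begin{enumerate}
\item $\gamma(\alpha,x)>n-1$ on a set of positive measure;
\item $K_M$ is semiample, as is the case if $M$ is projective and $n\leq3$.
\end{enumerate}
\end{corollary}

The second application concerns coverings. Boucksom and Diverio \cite{BD21} proved that $M$ is of general type if a covering carries a bounded strictly plurisubharmonic function. We allow any growth below that of $\log(1+|z|^2)$ on $\CC^n$.

\begin{theorem}\label{thm:cover}
Let $\widetilde M$ be a connected covering of a compact K\"ahler manifold $M$, and let $d$ be the distance from a base point in the lifted metric. Let $\phi$ be a plurisubharmonic function on $\widetilde M$ such that, for every $\varepsilon>0$,
\[
 \phi\leq\varepsilon\log(2+d)+C_\varepsilon .
\]
\begin{enumerate}
\item If $K_M$ is nef and $\phi$ is smooth and strictly plurisubharmonic on some nonempty open set, then $K_M$ is big.
\item If $\phi$ is smooth and strictly plurisubharmonic everywhere, then $K_M$ is ample.
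\end{enumerate}
\end{theorem}

Complex tori show that $o(\log d)$ cannot be replaced by $O(\log d)$.

These results fall short of the full picture in two respects. We do not settle the Yang--Zheng conjecture for non-K\"ahler manifolds. Also, we cannot remove the extra hypotheses in Corollary~\ref{cor:quasi} for a general Finsler or jet metric, although for Hermitian metrics they are unnecessary by \cite{Wan26}.

The proof of Theorem~\ref{thm:main} has two parts. Let $\omega_t$ be the twisted K\"ahler--Einstein form in the class $2\pi c_1(K_M)+t[\omega]$. Its volume is $O(t^{n-\nu})$. We adapt the variational argument of \cite{OAI26}, whose volume form was brought out in \cite{Zh26}, to obtain discs with
\[
 T(f,\omega_t)\leq1,\qquad |f'(0)|_\omega^2\geq c\,t^{-(n-\nu)/n}.
\]
The reward for the derivative is capped, so no hyperbolicity is needed.

The metric $\omega_t$ may be far smaller than $t\omega$ along such a disc. The second part overcomes this. We solve another Monge--Amp\`ere equation in a slightly smaller class, and deduce that
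\[
 \delta t\,T(f,\omega)\leq T(f,\omega_t)+1
\]
for \emph{all} discs centered in a set carrying most of the volume of $\omega_t$. The uniform distribution of that volume, used in the same way in \cite{WY16b,Wan26}, lets us reach almost every point.

Section~\ref{sec:conventions} contains the conventions and two estimates for discs. The variational argument is carried out in Section~\ref{sec:extremal}. Section~\ref{sec:canonical} proves Theorem~\ref{thm:main} and derives the applications.

\section{Conventions and jet metrics}\label{sec:conventions}

All manifolds are connected. We write $dd^c=\ii\partial\bar\partial$, and $\av u$ denotes the mean of $u$ on the unit circle. For a $(1,1)$-form $\eta$ on $\DD$, set
\[
 T(\eta)=\frac1{2\pi}\int_\DD\log\frac1{|z|^2}\,\eta,
 \qquad
 A(\eta)=\frac1{2\pi}\int_\DD\eta .
\]
We abbreviate $T(f^*\alpha)$ and $A(f^*\alpha)$ to $T(f,\alpha)$ and $A(f,\alpha)$. The formulas of Jensen and Stokes read
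\begin{equation}\label{eq:jensen}
 T(dd^cu)=\av u-u(0),\qquad A(dd^cu)=\tfrac12\av\partial_ru .
\end{equation}

We use two standard facts about holomorphic maps into a compact K\"ahler manifold $(M,\omega)$; see \cite[Chapter~4]{MS12}. A map of finite area on a punctured disc extends across the puncture. There are also $\varepsilon_0,C>0$ such that
\begin{equation}\label{eq:regularity}
 \int_{D(\zeta,r)}f^*\omega\leq\varepsilon_0
 \quad\Longrightarrow\quad
 |f'(\zeta)|^2\leq\frac C{r^2}\int_{D(\zeta,r)}f^*\omega .
\end{equation}

A \emph{jet metric of order $k$} on $M$ assigns a number $F(f)\geq0$ to the $k$-jet of each germ $f:(\CC,0)\to M$. We require that $F(f(\lambda\,\cdot))=|\lambda|F(f)$ and that
\begin{equation}\label{eq:jet-bounds}
 c\,|f'(0)|_\omega\leq F(f)\leq C\max_{1\leq j\leq k}|f^{(j)}(0)|^{1/j},
\end{equation}
where derivatives are taken in a fixed finite atlas of relatively compact charts. For a disc $f$, put $F_f(z)=F(f(z+\cdot))$.

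The metric has \emph{nonpositive curvature} if $\log F_f$ is subharmonic for every nonconstant disc $f$. Let $\alpha$ be a continuous semipositive $(1,1)$-form, not necessarily closed. The curvature is \emph{at most $-\alpha$} if, in addition,
\[
 dd^c\log F_f^2\geq f^*\alpha
\]
for every such $f$. For a Hermitian metric, nonpositive curvature means that the Chern holomorphic sectional curvature is nonpositive. Quasi-negativity then means that $\alpha$ can be chosen positive definite at some point.

Let $\alpha\geq0$ be a continuous $(1,1)$-form on any complex manifold. We define $\gamma(\alpha,x)$ as the supremum of the numbers $\gamma\geq0$ for which there is a quasi-plurisubharmonic function $\psi$ with
\begin{equation}\label{eq:pole}
 \psi\leq0,\qquad \alpha+dd^c\psi\geq0,\qquad
 \psi=\gamma\log|w|^2+O(1)\ \text{near }x .
\end{equation}
Here $w$ denotes coordinates centered at $x$. If $\alpha\geq a\,dd^c|w|^2$ on a coordinate ball $|w|<\varrho$, then $\gamma(\alpha,x)\geq a\varrho^2$. To see this, take
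\[
 \psi=a\varrho^2\Bigl(\log\frac{|w|^2}{\varrho^2}+1\Bigr)-a|w|^2
\]
on the ball and $\psi=0$ elsewhere.

\begin{lemma}\label{lem:pole}
Suppose that \eqref{eq:pole} holds. There is a constant $C$ with the following property. If $f$ is a closed disc centered at $x$ with $f'(0)\neq0$, and $u$ is subharmonic near $\overline\DD$ with $dd^cu\geq f^*\alpha$, then
\[
 \av u\geq u(0)+\gamma\log|f'(0)|^2-C .
\]
\end{lemma}

\begin{proof}
The function $v=\psi\circ f-\gamma\log|z|^2$ is bounded near $0$. It therefore extends across $0$ with $dd^cv\geq-f^*\alpha$, and $v(0)\geq\gamma\log|f'(0)|^2-C$. Thus $u+v$ is subharmonic. Since $v\leq0$ on the unit circle, the lemma follows from the mean value inequality.
\end{proof}

\begin{lemma}\label{lem:sup}
Let $F$ be a jet metric of nonpositive curvature on a compact K\"ahler manifold $M$. Then $M$ contains no rational curves, and every closed disc satisfies
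\begin{equation}\label{eq:sup}
 \sup_{|z|\leq1/4}F_f^2\leq C\bigl(1+T(f,\omega)\bigr).
\end{equation}
\end{lemma}

\begin{proof}
If $f:\CC\to M$ extends to $\mathbb P^1$, then $F_f$ tends to $0$ at infinity by \eqref{eq:jet-bounds}. Being subharmonic and nonnegative, it vanishes. Hence $f$ is constant.

Now let $f$ be a closed disc, and write $T=T(f,\omega)$. For $|\zeta|\leq1/2$, let $r(\zeta)$ be the largest $r\leq1/4$ such that $f$ has area at most $\varepsilon_0$ on $D(\zeta,r)$. By \eqref{eq:regularity}, $f$ maps $D(\zeta,c\,r(\zeta))$ into one chart. Cauchy's estimates and \eqref{eq:jet-bounds} give
\[
 F_f(\zeta)\leq C/r(\zeta).
\]

The area of $f$ on $D(0,3/4)$ is at most $CT$. For $s\leq1/4$, a $2s$-separated subset of $\{r(\zeta)<s\}$ therefore has at most $CT$ elements. So $\{r(\zeta)<s\}$ has measure at most $Cs^2T$. Integrating this bound gives
\[
 \int_{|\zeta|\leq1/2}F_f\leq C(1+T)^{1/2}.
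\]
Since $F_f$ is subharmonic, \eqref{eq:sup} follows.
\end{proof}

\section{An extremal disc estimate}\label{sec:extremal}

This section is devoted to the following estimate. The use of a maximizing disc and of frames that are orthonormal on the boundary comes from \cite{OAI26}. We give a full proof, because we need the bound on $T$ and because $M$ may contain entire or rational curves.

\begin{proposition}\label{prop:disc}
Let $\beta$ be a K\"ahler form on a compact manifold $M$ with $\Ric(\beta)\geq-\beta$, and let $\omega$ be a Hermitian form. For each $x\in M$ there is a closed disc $f$ centered at $x$ such that
\[
 T(f,\beta)\leq1,\qquad
 |f'(0)|_\omega^2\geq\frac1{14}\Bigl(\frac{\omega^n}{\beta^n}(x)\Bigr)^{1/n}.
\]
\end{proposition}

In this section, norms without a subscript are taken with respect to $\beta$. We write $T(f)=T(f,\beta)$ and $A(f)=A(f,\beta)$. Let $\rho>0$ be the supremum of $|f'(0)|_\omega$ over the closed discs centered at $x$ with $T(f)\leq1$. We may assume that $\rho<\infty$.

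\subsection{A maximizing disc}

For $\delta>0$, consider the functional
\begin{equation}\label{eq:functional}
 J_\delta(f)=\frac18\min\Bigl\{\frac{|f'(0)|_\omega^2}{\rho^2},\,4\Bigr\}-T(f)-\delta A(f)
\end{equation}
on holomorphic maps $f:\DD\to M$ of finite area with $f(0)=x$. Its supremum $m(\delta)$ lies in $[0,1/2]$.

\begin{lemma}\label{lem:maximizer}
The supremum is attained by a disc $f_\delta$. Moreover,
\[
 T(f_\delta)\leq\tfrac12,\qquad |f_\delta'(0)|_\omega\leq\rho,
 \qquad \lim_{\delta\to0}\delta A(f_\delta)=0 .
\]
\end{lemma}

\begin{proof}
Along a maximizing sequence, $T$ and $A$ are bounded. By \eqref{eq:regularity}, a subsequence converges locally uniformly away from finitely many points at which area concentrates. The origin is not such a point, because the area on $D(0,r)$ is at most $2\pi T/\log(1/r^2)$. The limit extends across the exceptional points, and it is a maximizer by Fatou's lemma.

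Since $m(\delta)\geq0$, we have $T(f_\delta)\leq1/2$. The definition of $\rho$, applied to $f_\delta(r\,\cdot)$ with $r\uparrow1$, gives $|f_\delta'(0)|_\omega\leq\rho$. Finally,
\[
 \delta A(f_\delta)\leq2\bigl(m(\delta/2)-m(\delta)\bigr).
\]
The right side tends to $0$ because $m$ is monotone and bounded.
\end{proof}

Fix $\delta$, and write $f=f_\delta$ and $f_r(z)=f(rz)$ for $1/2<r<1$. Until the end of this section, constants may depend on $f$ but not on $r$, and $o(1)$ refers to $r\uparrow1$. Shrinking the disc decreases both $T$ and $A$, so
\begin{equation}\label{eq:truncation}
 J_\delta(f_r)\geq m(\delta)-C(1-r).
\end{equation}
Since $f$ has finite area, \eqref{eq:regularity} gives $|f'(z)|\leq C/(1-|z|)$. Interpolating with the $L^2$ bound, we obtain
\begin{equation}\label{eq:Lp}
 \Lambda:=1+\|f_r'\|_{L^{5/2}(\DD)}\leq C(1-r)^{-1/5}.
\end{equation}

\subsection{Frames and deformations}

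A smooth Hermitian holomorphic vector bundle on $\overline\DD$ has a holomorphic frame that is smooth up to the boundary and orthonormal on the unit circle. This is the factorization theorem of Wiener and Masani \cite{WM57}; see \cite{Don92} for the smooth version. Let $e=(e_1,\ldots,e_n)$ be such a frame of $f_r^*T^{1,0}M$, and put $u=\sum_i|e_i|^2$.

\begin{lemma}\label{lem:frame}
The frame $e$, its dual frame, and $\|\nabla e\|_{L^2(\DD)}$ are bounded independently of $r$. In addition,
\begin{equation}\label{eq:frame}
 |\det e(0)|^2\geq e^{-1/2},\qquad
 A\bigl(dd^c(|z|^2u)\bigr)\leq n+A(f).
\end{equation}
\end{lemma}

\begin{proof}
There is a constant $K$, depending only on the curvature of $\beta$, such that
\[
 dd^c\log u\geq-Kf_r^*\beta,\qquad
 -dd^c\log|\det e|^2=f_r^*\Ric(\beta)\geq-Kf_r^*\beta .
\]
Let $G\geq0$ be the Green potential on $\DD$ with $dd^cG=-Kf^*\beta$. It is bounded. Indeed, the contribution of $D(z,(1-|z|)/2)$ to $G(z)$ is bounded by the derivative estimate for $f$, and outside that disc the Green kernel is bounded and the area is finite. The maximum principle gives
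\[
 u(z)\leq ne^{G(rz)},\qquad |\det e(z)|^2\geq e^{-G(rz)} .
\]
Hence the frame and its dual are bounded.

By \eqref{eq:jensen},
\[
 \log|\det e(0)|^2=T(f_r,\Ric(\beta))\geq-T(f)\geq-\tfrac12 .
\]
On the unit circle the Gram matrix of $e$ is the identity. Its trace $u$ and the logarithm of its determinant thus have the same radial derivative there. Consequently,
\[
 A(dd^cu)=-A(f_r,\Ric(\beta))\leq A(f).
\]
The second inequality in \eqref{eq:frame} follows from \eqref{eq:jensen}, since $u=n$ on the circle.

Finally, a holomorphic section $s$ along a disc $g$ satisfies
\begin{equation}\label{eq:bochner}
 \partial_z\partial_{\bar z}|s|^2=|\nabla_zs|^2-R^\beta(g',\bar g',s,\bar s).
\end{equation}
Summing over the $e_i$ and integrating bounds $\|\nabla e\|_{L^2}$.
\end{proof}

Put $\tau_r=(1-r)^{1/3}$. By \eqref{eq:Lp},
\begin{equation}\label{eq:scales}
 \Lambda\tau_r=o(1),\qquad 1-r=o(\tau_r^2).
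\end{equation}

\begin{lemma}\label{lem:deformation}
Fix $i$. For $r$ close to $1$ there is a holomorphic map $\Phi(z,\tau)$, defined for $z\in\DD$ and $|\tau|<2\tau_r$, with
\[
 \Phi(\cdot,0)=f_r,\qquad \Phi(0,\tau)=x,\qquad \partial_\tau\Phi(z,0)=ze_i(z).
\]
The discs $\Phi_\tau=\Phi(\cdot,\tau)$ have finite area and lie within distance $o(1)$ of $f_r$. Moreover, the mean of $T(\Phi_\tau)+\delta A(\Phi_\tau)$ over $|\tau|=\tau_r$ is at most
\begin{equation}\label{eq:cost}
 T(f_r)+\delta A(f_r)
 +\tau_r^2\Bigl(1+\delta A\bigl(dd^c|ze_i|^2\bigr)+o(1)\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
We first choose a smooth map $E(y,\xi)$ from a neighborhood of the zero section of $T^{1,0}M$ to $M$. It is required to be holomorphic in $\xi$ and to have the form $y+\xi+O(|\xi|^2)$ in coordinates. To construct it, take a partition of unity $\chi_l$ subordinate to charts $w_l$, and invert the maps
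\[
 y'\longmapsto\sum_l\chi_l(y)\,(dw_l)_y^{-1}\bigl(w_l(y')-w_l(y)\bigr).
\]

For a small section $\xi$ along $f_r$, the map $E(f_r,\xi)$ is holomorphic exactly when
\[
 \partial_{\bar z}\xi+(\partial_\xi E)^{-1}(\partial_{\bar y}E)\,\overline{f_r'}=0 .
\]
Write $\xi=\sum_la_le_l$. Since $\partial_{\bar y}E=O(|\xi|^2)$, Lemma~\ref{lem:frame} turns this into an equation
\[
 \partial_{\bar z}a=b(z,a),\qquad |b(z,a)|\leq C|f_r'(z)|\,|a|^2,
\]
where $b$ is holomorphic in $a$ for $|a|\leq c$.

Let $\mathcal C$ be the Cauchy transform minus its value at $0$. It is bounded from $L^{5/2}(\DD)$ to $C^0(\overline\DD)\cap W^{1,2}(\DD)$. Let $\mathbf e_i$ be the $i$th basis vector of $\CC^n$. For $|\tau|\leq c/\Lambda$, the contraction principle in $C^0(\overline\DD)$ solves
\[
 a=\tau z\,\mathbf e_i+\mathcal C\,b(\cdot,a).
\]
The solution is holomorphic in $\tau$, vanishes at $z=0$, and satisfies
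\[
 \|a-\tau z\,\mathbf e_i\|_{C^0\cap W^{1,2}}\leq C\Lambda|\tau|^2 .
\]
Set $\Phi=E(f_r,\sum_la_le_l)$. By \eqref{eq:scales} and Cauchy's estimate in $\tau$, both $a$ and $\partial_\tau a-z\,\mathbf e_i$ are $o(1)$ in $C^0\cap W^{1,2}$, uniformly for $|\tau|\leq\tau_r$.

Because $\beta$ is closed, we have
\[
 \partial_\tau\partial_{\bar\tau}|\partial_z\Phi|^2
 =\partial_z\partial_{\bar z}|\partial_\tau\Phi|^2 .
\]
As $\partial_\tau\Phi$ vanishes at $z=0$, it follows that
\[
 \partial_\tau\partial_{\bar\tau}\bigl(T(\Phi_\tau)+\delta A(\Phi_\tau)\bigr)
 =\av|\partial_\tau\Phi|^2+\delta A\bigl(dd^c_z|\partial_\tau\Phi|^2\bigr).
\]
To justify this, apply it on smaller discs in $z$ and pass to the limit in the sense of distributions in $\tau$, using \eqref{eq:bochner}.

By \eqref{eq:bochner}, the right side involves only the values of $\Phi$ and $\partial_\tau\Phi$ and quadratic integrals of their first derivatives in $z$. The norms $\|f_r'\|_{L^2}$, $\|e\|_{C^0}$ and $\|\nabla e\|_{L^2}$ are bounded. Hence, for $|\tau|\leq\tau_r$, the right side differs by $o(1)$ from its value at $\tau=0$. That value is $1+\delta A(dd^c|ze_i|^2)$. Jensen's formula in $\tau$ now gives \eqref{eq:cost}.
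\end{proof}

\subsection{The volume inequality}

\begin{proof}[Proof of Proposition~\ref{prop:disc}]
For the family in Lemma~\ref{lem:deformation}, the vector $v(\tau)=\Phi_\tau'(0)\in T^{1,0}_xM$ is holomorphic in $\tau$, and $v'(0)=e_i(0)$. The mean of $|v|_\omega^2$ on $|\tau|=\tau_r$ is therefore at least
\[
 |f_r'(0)|_\omega^2+\tau_r^2|e_i(0)|_\omega^2 .
\]
Since $\Phi_\tau$ is uniformly close to $f_r$, we have $|v|_\omega<2\rho$ for $r$ close to $1$. So the cap in \eqref{eq:functional} is inactive.

We average the inequality $J_\delta(\Phi_\tau)\leq m(\delta)$ over $|\tau|=\tau_r$ and sum over $i$. By \eqref{eq:truncation}, \eqref{eq:frame}, \eqref{eq:scales} and \eqref{eq:cost},
\[
 \frac1{8\rho^2}\sum_i|e_i(0)|_\omega^2\leq n+\delta\bigl(n+A(f_\delta)\bigr)+o(1).
\]
The arithmetic--geometric mean inequality and \eqref{eq:frame} give
\[
 \sum_i|e_i(0)|_\omega^2\geq n\,e^{-1/2}\Bigl(\frac{\omega^n}{\beta^n}(x)\Bigr)^{1/n}.
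\]
Let $r\uparrow1$, and then let $\delta\downarrow0$. By Lemma~\ref{lem:maximizer},
\[
 \rho^2\geq\frac1{8e^{1/2}}\Bigl(\frac{\omega^n}{\beta^n}(x)\Bigr)^{1/n}.
\]
Since $8e^{1/2}<14$, the proposition follows.
\end{proof}

\section{Growth of discs and positivity of the canonical bundle}\label{sec:canonical}

\subsection{The auxiliary metrics}

Assume that $K_M$ is nef and $\nu<n$. For $0<t\leq1$, the class $2\pi c_1(K_M)+t[\omega]$ is K\"ahler. The Aubin--Yau theorem \cite{Aubin78,Yau78} gives a smooth solution of
\begin{equation}\label{eq:KE}
 \omega_t=-\Ric(\omega)+t\omega+dd^c\varphi_t>0,
 \qquad \omega_t^n=e^{\varphi_t}\omega^n .
\end{equation}
In particular,
\[
 \Ric(\omega_t)=-\omega_t+t\omega\geq-\omega_t .
\]

The volume $V(t)=\int_M\omega_t^n$ is a polynomial of degree at most $n$ with nonnegative coefficients. It vanishes to order $n-\nu$ at $0$. Thus
\begin{equation}\label{eq:volume}
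 V(t)\leq Ct^{n-\nu},\qquad
 V((1-\delta)t)\geq(1-\delta)^nV(t)\quad(0<\delta<1).
\end{equation}
Let $\mu_t=\omega_t^n/V(t)$ be the associated probability measure.

\begin{lemma}[{cf.~\cite{WY16b,Wan26}}]\label{lem:distribution}
There is a constant $C$, independent of $t$, such that $\omega_t^n\leq CV(t)\,\omega^n$. For each $\eta>0$ there is $c(\eta)>0$, independent of $t$, such that
\[
 \int_E\omega^n\geq\eta\quad\Longrightarrow\quad\mu_t(E)\geq c(\eta)
\]
for every Borel set $E\subset M$.
\end{lemma}

\begin{proof}
The functions $v_t=\varphi_t-\sup_M\varphi_t$ satisfy $dd^cv_t\geq-C\omega$ and $\sup_Mv_t=0$. Hence $\int_M|v_t|\,\omega^n\leq C_1$. By Jensen's inequality, $\int_E\omega^n\geq\eta$ implies
\[
 \int_Ee^{v_t}\omega^n\geq\eta\,e^{-C_1/\eta}.
\]
Both assertions follow from this, from $v_t\leq0$, and from the formula
\[
 \mu_t=\frac{e^{v_t}\omega^n}{\int_Me^{v_t}\omega^n}.\qedhere
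\]
\end{proof}

\subsection{Comparison of the characteristics}

The next lemma compares $t\omega$ with $\omega_t$ after integration over a disc. Only the center of the disc is restricted.

\begin{lemma}\label{lem:comparison}
For $0<t\leq1$ and $0<\delta<1$, there is a closed set $G_{t,\delta}\subset M$ with
\[
 \mu_t(G_{t,\delta})\geq1-2n\delta
\]
such that every closed disc centered in $G_{t,\delta}$ satisfies
\begin{equation}\label{eq:comparison}
 \delta t\,T(f,\omega)\leq T(f,\omega_t)+1 .
\end{equation}
\end{lemma}

\begin{proof}
The class of $\omega_t-\delta t\omega$ is K\"ahler, with volume $V((1-\delta)t)$. By the Aubin--Yau theorem there is a smooth function $u$ with
\[
 \sigma:=\omega_t-\delta t\omega+dd^cu>0,\qquad \sigma^n=e^u\omega_t^n .
\]
At a maximum point of $u$ we have $0<\sigma\leq\omega_t$. Hence $u\leq0$ everywhere. Integrating the equation and using \eqref{eq:volume}, we find
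\[
 \int_M(1-e^u)\,d\mu_t\leq1-(1-\delta)^n\leq n\delta .
\]
So $G_{t,\delta}=\{u\geq-1\}$ has $\mu_t$-measure at least $1-2n\delta$.

If $f(0)\in G_{t,\delta}$, then \eqref{eq:jensen} gives
\[
\begin{aligned}
 0\leq T(f,\sigma)
 &=T(f,\omega_t)-\delta t\,T(f,\omega)+\av(u\circ f)-u(f(0))\\
 &\leq T(f,\omega_t)-\delta t\,T(f,\omega)+1 .
\end{aligned}
\]
This is \eqref{eq:comparison}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $t_j=1/j$, and put
\[
 G=\bigcup_{l\geq2}\ \bigcap_{J\geq1}\ \bigcup_{j\geq J}G_{t_j,1/l}.
\]
We claim that $G$ has full measure. Suppose that $E=M\setminus G$ has $\omega^n$-measure $2\eta>0$. Choose $\delta=1/l$ with $2n\delta<c(\eta)$. Every point of $E$ lies in $G_{t_j,\delta}$ for only finitely many $j$. Thus $E\setminus G_{t_j,\delta}$ has $\omega^n$-measure at least $\eta$ for large $j$. Lemmas~\ref{lem:distribution} and~\ref{lem:comparison} then give
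\[
 c(\eta)\leq\mu_{t_j}(M\setminus G_{t_j,\delta})\leq2n\delta,
\]
a contradiction.

Let $x\in G$. Choose $\delta$ and a subsequence of the $t_j$ such that $x\in G_{t_j,\delta}$ along it. Apply Proposition~\ref{prop:disc} with $\beta=\omega_{t_j}$. By Lemma~\ref{lem:distribution} and \eqref{eq:volume}, we obtain closed discs $f_j$ centered at $x$ with
\[
 T(f_j,\omega_{t_j})\leq1,\qquad
 R_j^2\geq c\,V(t_j)^{-1/n}\geq c'\,t_j^{-(n-\nu)/n}.
\]
In particular, $R_j\to\infty$. By \eqref{eq:comparison},
\[
 T(f_j,\omega)\leq\frac2{\delta t_j}\leq C R_j^{\,2n/(n-\nu)} .\qedhere
\]
\end{proof}

\subsection{Nonpositive curvature}

We need two known facts about a compact K\"ahler manifold $M$ without rational curves.

First, $K_M$ is nef. This follows from the theorems of Ou \cite[Theorem~1.1]{Ou25} and Cao--H\"oring \cite[Theorem~1.3]{CH20}, as explained in \cite[Section~4.1]{Wan26}.

Second, $K_M$ is ample if $\nu=n$. In that case $K_M$ is big by \cite[Theorem~0.5]{DP04}. So $M$ is Moishezon and K\"ahler, hence projective, and \cite[Lemma~2.1]{DT19} applies.

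\begin{proof}[Proof of Theorem~\ref{thm:jet}]
By Lemma~\ref{lem:sup}, $M$ has no rational curves. Hence $K_M$ is nef, and $\nu<n$ unless $K_M$ is ample. Assume that $\nu<n$, and put $p=n/(n-\nu)$. For $x$ and $f_j$ as in Theorem~\ref{thm:main}, set
\[
 m_j(r)=\max_{|z|\leq r}F_{f_j}(z).
\]
By \eqref{eq:jet-bounds} and \eqref{eq:sup},
\begin{equation}\label{eq:two-sided}
 cR_j\leq F_{f_j}(0)\leq m_j(1/4)\leq C_xR_j^{\,p}.
\end{equation}

To prove (1), recall that $\log m_j$ is a nondecreasing convex function of $\log r$. For large $j$, choose $r_j$ with $r_jm_j(r_j)=1$. By \eqref{eq:two-sided}, $r_j\leq1/(cR_j)$. Put
\[
 g_j(z)=f_j(r_jz),\qquad \varrho_j=\frac1{4r_j}\longrightarrow\infty .
\]
Then
\[
 \max_{|z|\leq1}F_{g_j}=1,\qquad
 \max_{|z|\leq\varrho_j}F_{g_j}\leq C_x\,r_jR_j^{\,p}\leq C_x'\varrho_j^{\,p-1}.
\]
By convexity, there are numbers $\varepsilon_j\to0$ such that
\begin{equation}\label{eq:growth}
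 \max_{|z|\leq\varrho}F_{g_j}\leq\varrho^{\,p-1+\varepsilon_j}
 \qquad(1\leq\varrho\leq\varrho_j).
\end{equation}

Now let $x_0\in M$ be arbitrary. Choose points $x_l\to x_0$ to which Theorem~\ref{thm:main} applies. For each $l$, select one of the maps $g_j$ centered at $x_l$ with $\varrho_j\geq l$ and $\varepsilon_j\leq1/l$. By \eqref{eq:jet-bounds} and \eqref{eq:growth}, a subsequence of the selected maps converges locally uniformly to an entire map $g$ with
\[
 g(0)=x_0,\qquad |g'(z)|_\omega\leq C\max\{1,|z|\}^{p-1}.
\]
If $g$ were constant, the upper bound in \eqref{eq:jet-bounds} would force $F_{g_j}\to0$ uniformly on $\overline\DD$, contrary to our normalization. Since $p-1=\nu/(n-\nu)$, this proves (1).

For (2), let $\gamma$ be a number for which \eqref{eq:pole} holds at $x$. Apply Lemma~\ref{lem:pole} to the disc $f_j(z/4)$ and the function $u(z)=\log F_{f_j}(z/4)^2$. Together with \eqref{eq:two-sided}, it gives
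\[
 (1+\gamma)\log R_j^2-C\leq p\log R_j^2+C .
\]
Letting $j\to\infty$, we conclude that $\gamma\leq p-1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:quasi}]
If $\nu<n$, then $\nu/(n-\nu)\leq n-1$. So (1) follows from Theorem~\ref{thm:jet}(2).

For (2), suppose that $K_M$ is semiample but not ample. A general fiber $N$ of the associated fibration is a compact K\"ahler manifold of dimension $n-\nu>0$, and $K_N$ is numerically trivial. We may choose $N$ to meet the open set where $\alpha>0$. The jet metric restricts to $N$, with curvature at most $-\alpha|_N$. Theorem~\ref{thm:jet}(2), applied to $N$, gives $\gamma(\alpha|_N,x)=0$ for almost every $x\in N$. But this number is positive on a nonempty open subset of $N$, a contradiction.

If $M$ is projective and $n\leq3$, the nef bundle $K_M$ is semiample by the abundance theorem \cite{Kaw92}.
\end{proof}

\subsection{Coverings}

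\begin{proof}[Proof of Theorem~\ref{thm:cover}]
To prove (1), suppose that $\nu<n$, and again put $p=n/(n-\nu)$. Choose a point $\tilde x$ near which $\phi$ is smooth and strictly plurisubharmonic, and whose image in $M$ satisfies the conclusion of Theorem~\ref{thm:main}. We may measure $d$ from $\tilde x$. Lift the discs $f_j$ to discs $\tilde f_j$ centered at $\tilde x$.

Choose a continuous form $\alpha$ with $0\leq\alpha\leq dd^c\phi$ that is positive definite at $\tilde x$. Then \eqref{eq:pole} holds at $\tilde x$ for some $\gamma>0$. By Lemma~\ref{lem:pole},
\begin{equation}\label{eq:cover-lower}
 \av\,\phi\bigl(\tilde f_j(z/2)\bigr)\geq\gamma\log R_j^2-C .
\end{equation}

We next bound the distance traveled by $\tilde f_j$. Write $T_j=T(f_j,\omega)$, and put $s_j=e^{-C_0(1+T_j)}$. If $C_0$ is large, the area of $f_j$ on $D(0,2s_j)$ is at most $\varepsilon_0$. By \eqref{eq:regularity}, $d\circ\tilde f_j\leq C$ on $D(0,s_j)$. Integrating along radii and using the Cauchy--Schwarz inequality, we obtain
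\[
 \av\,d\bigl(\tilde f_j(z/2)\bigr)
 \leq C+C\Bigl(\log\frac1{s_j}\int_{|z|\leq1/2}f_j^*\omega\Bigr)^{1/2}
 \leq C(1+T_j).
\]
The growth hypothesis on $\phi$, the concavity of the logarithm, and Theorem~\ref{thm:main} now give
\[
 \av\,\phi\bigl(\tilde f_j(z/2)\bigr)\leq\varepsilon p\log R_j^2+C_\varepsilon' .
\]
For $\varepsilon p<\gamma$, this contradicts \eqref{eq:cover-lower} as $j\to\infty$. Hence $\nu=n$, and $K_M$ is big by \cite[Theorem~0.5]{DP04}.

For (2), a rational curve in $M$ would lift to $\widetilde M$. The function $\phi$ would be constant on the lift, which is impossible if $\phi$ is strictly plurisubharmonic. So $M$ has no rational curves and $K_M$ is nef. By (1), $\nu=n$, and therefore $K_M$ is ample.
\end{proof}

\begin{remark}\label{rem:exponent}
When $K_M$ is semiample, Theorem~\ref{thm:main} applied to the smooth fibers of its fibration gives the exponent $2$ for every $\nu<n$. We expect $2$ to be the correct exponent in general. By the proof of Theorem~\ref{thm:jet}(2), this would remove both extra hypotheses from Corollary~\ref{cor:quasi}.
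\end{remark}

\begin{remark}\label{rem:scope}
The jet metric is never required to be K\"ahler, Hermitian, or smooth. The K\"ahler structure of $M$ is essential to our method. It provides the auxiliary metrics, and it reduces the second variation in Lemma~\ref{lem:deformation} to boundary terms.
\end{remark}

\end{document}
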